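\documentclass[12pt,a4paper]{article}
\usepackage{latexsym,amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\cof}{\mathrm{cof}\,}
\newcommand{\qed}{\hfill $\Box$\medskip}
\begin{document}

\title{On the endpoint of the restriction form of the Brascamp-Lieb inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We remove the loss $R^\eps$ from the Fourier restriction form of the Brascamp-Lieb inequality for all simple data, in any codimension. The submanifolds are of class $C^{1,\beta}$ and no curvature is assumed. The proof uses Brenier potentials, and it also covers the data whose critical subspaces do not cut the normal spaces.
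\end{abstract}

\noindent{\bf Introduction}

\medskip
For a compact piece $S$ of a submanifold of $\R^n$, with surface measure $\sigma_S$, the extension operator is
$$\E_S f(x)=\int_S e^{i\langle x,\xi\rangle}f(\xi)\,d\sigma_S(\xi).$$
Given pieces $S_1,\dots,S_m$ and positive exponents $p_1,\dots,p_m$, we are interested in the inequality
$$\int_{\R^n}\prod_{j=1}^m|\E_{S_j}f_j|^{2p_j}\le C\prod_{j=1}^m\|f_j\|_{L^2(S_j)}^{2p_j}.\eqno(\mathrm R)$$
When the $S_j$ are flat, Plancherel's theorem turns (R) into a Brascamp-Lieb inequality. The endpoint problem asks whether (R) survives when the $S_j$ are curved and their tangent spaces form Brascamp-Lieb data with finite constant. For $n$ transversal hypersurfaces and $p_j=1/(n-1)$, this is the multilinear restriction conjecture of Bennett, Carbery and Tao \cite{BCT}, who proved the estimate on balls of radius $R$ with a loss $R^\eps$. Bennett, Bez, Flock and Lee \cite{BBFL} obtained the same loss for arbitrary data.

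The corresponding Kakeya inequalities hold without loss, by the theorems of Guth \cite{G1} for lines and Zhang \cite{Z} for planes of any dimension. See also \cite{ZK}, and \cite{Cur} for a recent curved version. However, the usual passage from Kakeya to restriction costs a constant factor at each of $\log\log R$ scales, which leaves a power of $\log R$. Tao \cite{T} removed the loss for hypersurfaces when $p_j>1/(n-1)$. Carbery, H\"anninen and Valdimarsson showed that the endpoint for hypersurfaces would follow from the Mizohata-Takeuchi conjecture, but Cairo disproved that conjecture; see \cite{Ca}.

We prove (R) for all simple data, whatever the codimensions. We also prove it for a larger class, which contains all data made of hypersurfaces. We do not settle the problem for every datum: the remaining case is described in Remark 3.

\medskip
The idea comes from Barthe's proof of the Brascamp-Lieb inequality and of its reverse form \cite{B}. There, Brenier's theorem expresses densities through Hessians of convex functions, and the determinant inequality governing the Gaussian case is applied at each point. We use one potential $\psi$ on the whole space, with bounded gradient, and write for a probability density $g$
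$$g\le\det D^2\psi\le C\prod_j\det\big(D^2\psi|_{H_j}\big)^{c_j},$$
where the $H_j$ are normal spaces. The integral of $\det(D^2\psi|_H)$ over a plane parallel to $H$ is the volume of a gradient image, so it is bounded.

Waves do not follow planes exactly, so the potential has to be carried from one scale to the next. The losses are summable as long as its Hessian is well conditioned. When it is not, the determinant inequality either gains a power of the scale, or exhibits a critical subspace along which the dimension can be lowered.

\medskip
In the first section, we state the result and reduce it to a factorization theorem and a weighted $L^2$ estimate. Section 2 studies the determinant inequality, and section 3 contains what we need about convex potentials. The factorization theorem is proved in section 4 and the weighted estimate in section 5.

\medskip
Several other ideas are borrowed. Serre \cite{S} obtained inequalities of Loomis-Whitney type by testing divergence-free tensors against a Brenier map. The formulation as a factorization goes back to \cite{G1,CV} and is developed in \cite{CHV}. Splitting along critical subspaces is the method of \cite{BCCT}. Inductions on scales with summable losses appear in \cite{BBBCF,T}, Kakeya estimates for Lipschitz curves with a small power loss in \cite{G2}, and good points of random grids in \cite{NTV}.

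\section{The inequality and its reduction to a factorization}

We fix positive numbers $c_1,\dots,c_m$ and integers $1\le k_j\le n$ such that $\sum_j c_jk_j=n$, and we put $\bar c=\sum_j c_j$. A {\it datum} is a tuple $(H_1,\dots,H_m)$ of subspaces of $\R^n$ with $\dim H_j=k_j$. It is {\it feasible} if
\begin{equation}\label{feas}
\sum_{j=1}^m c_j\dim(H_j\cap W)\le\dim W\qquad\text{for every subspace }W.
\end{equation}
A subspace $W\ne\{0\},\R^n$ giving equality is {\it critical}. A feasible datum is {\it simple} if it has no critical subspace. We call it {\it unmixed} if, for every critical $W$ and every $j$, either $H_j\subset W$ or $H_j\cap W=\{0\}$.

\begin{theo}\label{main}
Let $0<\beta\le1$. For each $j$, let $S_j$ be a compact subset of a $C^{1,\beta}$ submanifold of $\R^n$ of codimension $k_j<n$. Assume that for all $\xi_j\in S_j$, the normal spaces at $\xi_1,\dots,\xi_m$ form a simple datum, or more generally an unmixed one. Then {\rm(R)} holds with $p_j=c_j/(\bar c-1)$.
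\end{theo}

\noindent{\bf Remark 1:} In terms of the $p_j$, feasibility reads $\sum_j p_j(n-k_j)=n$ and $\dim W\le\sum_j p_j\dim(W/(W\cap H_j))$. By \cite{BCCT}, this is the condition for the Brascamp-Lieb constant of the projections onto the tangent spaces to be finite. So the exponents are those of \cite{BBFL}. By Lemma \ref{comp} below, our hypothesis is open: if it holds at one tuple of points, it holds for small pieces around them.

\medskip
\noindent{\bf Remark 2:} Take $k_j=k<n$ and $c_j=n/(mk)$. If $m$ is large in terms of $n$, a generic datum is simple. Indeed, by a dimension count, a subspace of dimension $0<l<n$ meets all but at most $n^2$ of the $H_j$ in the generic dimension $\max(0,k+l-n)$, which is less than $kl/n$. At the other extreme, a feasible datum made of lines is always unmixed. The choice $m=n$, $k_j=c_j=1$ gives the endpoint estimate conjectured in \cite{BCT}.

\medskip
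\noindent{\bf Remark 3:} The theorem does not apply when a critical subspace cuts some $H_j$ in a non-trivial proper subspace. An example is given by three planes with direct sum $\R^6$ and $c_j=1$.

\medskip
A {\it layered set} is a finite set $E$ with a map $x:E\to\R^n$ and a pseudo-ultrametric $d$. For $e,e'\in E$ we write $r=|x(e)-x(e')|$. Let $0<\alpha<1$.
\begin{itemize}
\item A subset of $E$ is a {\it sheet} if any two distinct elements of it satisfy $r\ge1$ and $d(e,e')\le r^{1+\alpha}$.
\item A subset of $E$ is a {\it chain} of direction $H$ if any two distinct elements of it satisfy
$$r\ge1,\qquad\dist(x(e)-x(e'),H)\le r^{1-\alpha},\qquad d(e,e')\le r.$$
\end{itemize}
Chains are rough versions of planes parallel to $H$. The function $d$ only serves the induction on the dimension; subsets of $\Z^n$ are layered with $d=0$. For $w:E\to\R_+$ and $\Gamma\subset E$ we put $w(\Gamma)=\sum_{e\in\Gamma}w(e)$.

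\begin{theo}\label{fact}
Let $\K$ be a compact set of unmixed data and $0<\alpha<1$. There is a constant $C$ with the following property. Let $\V_1,\dots,\V_m$ be non-empty compact sets of subspaces with $\V_1\times\dots\times\V_m\subset\K$. Let $E$ be a layered set, and let $g:E\to\R_+$ have sum at most $1$ on every sheet. Then there are $w_j:E\to\R_+$ such that
$$g\le\prod_{j=1}^m w_j^{c_j}\qquad\text{and}\qquad w_j(\Gamma)\le C$$
for every $j$ and every chain $\Gamma$ with direction in $\V_j$.
\end{theo}

By homogeneity, if the sums of $g$ on sheets are at most $\prod_j a_j^{c_j}$, one gets $w_j(\Gamma)\le Ca_j$.

\begin{theo}\label{wave}
There is $\alpha>0$, depending only on $\beta$, with the following property. Let $S$ be a compact subset of a $C^{1,\beta}$ submanifold. Let $w:\Z^n\to\R_+$ be finitely supported, with $w(\Gamma)\le1$ for every chain whose direction is a normal space at a point of $S$. Then
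$$\sum_{x\in\Z^n}w(x)\sup_{x+[0,1]^n}|\E_Sf|^2\le C_S\|f\|_{L^2(S)}^2.$$
\end{theo}

\noindent{\bf Proof of Theorem \ref{main}:} Let $\V_j$ be the set of normal spaces of $S_j$. For $x\in\Z^n$, let $\rho_j(x)$ be the supremum of $|\E_{S_j}f_j|^2$ on $x+[0,1]^n$, and let $F=\prod_j\rho_j^{p_j}$. Take a finite set $E\subset\Z^n$ with $F(E)>0$, and apply Theorem \ref{fact} to $g=F/F(E)$. By H\"older's inequality,
$$F(E)^{1-1/\bar c}=\sum_E g^{1/\bar c}\prod_j\rho_j^{c_j/\bar c}\le\prod_j\Big(\sum_E w_j\rho_j\Big)^{c_j/\bar c}.$$
Theorem \ref{wave} gives $F(E)\le C\prod_j\|f_j\|_2^{2p_j}$, uniformly in $E$. \qed

The same computation yields an endpoint Kakeya inequality for rough planes.

\begin{coro}
Let the $\V_j$ be as in Theorem \ref{fact}, with all $k_j<n$, and let $p_j=c_j/(\bar c-1)$. If $\mathcal T_j$ is a finite family of chains of $\Z^n$ with directions in $\V_j$, then
$$\sum_{x\in\Z^n}\prod_j\Big(\sum_{\Gamma\in\mathcal T_j}\mathbf 1_\Gamma(x)\Big)^{p_j}\le C\prod_j(\#\mathcal T_j)^{p_j}.$$
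\end{coro}

We shall use two elementary devices. First, a $1$-separated subset of $\R^n$ is a union of $O(R^n)$ sets that are $R$-separated. So, at the cost of a constant, chains and sheets may be assumed to be as separated as we wish.

The second one creates gaps between dyadic cubes, which are always taken half-open. Let $0<\eps<1$, and let $R_0\le R_1$ be powers of $2$. Consider the translates of the dyadic grid by the vectors of $\Z^n\cap[0,R_1)^n$. A point is {\it good} for such a grid if, for each cube $Q$ containing it, of side $s\in[R_0,R_1]$, its distance to $\partial Q$ is at least $s^{1-\eps}$. Hence good points in different cubes of side $s$ are at distance at least $s^{1-\eps}$. We always take $R_1$ so large that the good points of the finite set under study lie in one cube of side $R_1$.

\begin{lem}\label{good}
If $R_0$ is large in terms of $n$ and $\eps$, every point is good for at least half of the grids. In Theorem \ref{fact} one may therefore fix a grid and assume that all the points $x(e)$ are good, provided the constant obtained does not depend on the grid.
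\end{lem}
{\bf Proof:} The proportion of grids that fail at side $s$ is at most $3ns^{-\eps}$, and we sum over $s\ge R_0$. Suppose that for each grid we have weights on the good points. Extend them by $0$ and let $\bar w_j$ be their averages over the grids. H\"older's inequality gives $\prod_j\bar w_j^{c_j/\bar c}\ge\frac12g^{1/\bar c}$, so the weights $2\bar w_j$ are suitable. \qed

\section{The determinant inequality}

Distances between subspaces are measured by the operator norm of the difference of the orthogonal projections $P_H$. We write $A\lesssim B$ for $A\le CB$, where $C$ depends only on the fixed parameters.

\begin{lem}\label{comp}
Let $\K$ be a compact set of unmixed data. There is $\varphi_0\in(0,1)$ with the following property. Let $(H_j)\in\K$, let $W$ be a subspace, and let $H'_j\subset H_j$ be subspaces whose unit vectors are all within $\varphi_0$ of $W$. Then
$$\sum_jc_j\dim H_j'\le\dim W.$$
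If equality holds and $0<\dim W<n$, each $H_j'$ is $\{0\}$ or $H_j$. Moreover, $\K$ has a compact neighbourhood $\K'$ made of unmixed data.
\end{lem}
{\bf Proof:} Otherwise, take counterexamples with $\varphi_0\to0$, and extract a convergent subsequence along which all dimensions are constant. In the limit, $H_j'\subset H_j\cap W$, so the inequality follows from (\ref{feas}). If it is an equality, then $W$ is critical and $H'_j=H_j\cap W$, which is $\{0\}$ or $H_j$. This is a contradiction.

If $(\tilde H_j)$ is within $\varphi_0/2$ of $(H_j)\in\K$, we apply the first part to $H_j'=P_{H_j}(\tilde H_j\cap W)$, which has the same dimension as $\tilde H_j\cap W$. It follows that $(\tilde H_j)$ is unmixed. \qed

Let $B$ be positive definite, with eigenvalues $\lambda_1\le\dots\le\lambda_n$ and orthonormal eigenvectors $e_1,\dots,e_n$. Let $W_l$ be the span of $e_1,\dots,e_l$. We denote by $B|_H$ the restriction of the quadratic form $B$ to $H$. The next lemma combines the Cauchy-Binet formula, as in \cite[section 2]{B}, with a greedy selection of the kind used in \cite{BCCT,BBFL}.

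\begin{lem}\label{det}
Let $0<\varphi\le\varphi_0/\sqrt n$. To each subspace $H$ and each $l<n$ one can attach a subspace $H^{(l)}\subset H$, whose unit vectors are within $\sqrt n\,\varphi$ of $W_l$, in such a way that for all $(H_j)\in\K$,
\begin{equation}\label{detineq}
\prod_j\det(B|_{H_j})^{c_j}\ge\varphi^{2n}\det B\;\prod_{l=1}^{n-1}\Big(\frac{\lambda_{l+1}}{\lambda_l}\Big)^{l-\sum_jc_j\dim H_j^{(l)}}.
\end{equation}
The exponents in the last product are non-negative. In particular,
\begin{equation}\label{BL}
\det B\lesssim\prod_j\det(B|_{H_j})^{c_j}.
\end{equation}
\end{lem}
{\bf Proof:} Let $k=\dim H$. For $i=n,n-1,\dots,1$, select $i$ if $P_He_i$ is at distance more than $\varphi$ from the span of the vectors $P_He_{i'}$ already selected. Let $I$ be the set of selected indices. Let $H^{(l)}$ be the orthogonal complement in $H$ of the $P_He_i$ with $i\in I$ and $i>l$.

A unit vector $v\in H^{(l)}$ satisfies $|\langle v,e_i\rangle|\le\varphi$ for all $i>l$, so it is within $\sqrt n\,\varphi$ of $W_l$. For $l=0$ this forces $H^{(0)}=\{0\}$. Hence $\#I=k$ and $\dim H^{(l)}=\#(I\cap[1,l])$.

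On $H$ we have $B|_H=\sum_i\lambda_i\,P_He_i\otimes P_He_i$. Keeping only the term $I$ in the Cauchy-Binet formula, we get
$$\det(B|_H)\ge\varphi^{2k}\prod_{i\in I}\lambda_i=\varphi^{2k}\lambda_n^k\prod_{l=1}^{n-1}\Big(\frac{\lambda_{l+1}}{\lambda_l}\Big)^{-\dim H^{(l)}}.$$
Since $\det B=\lambda_n^n\prod_l(\lambda_{l+1}/\lambda_l)^{-l}$, this gives (\ref{detineq}). The sign of the exponents comes from Lemma \ref{comp}. \qed

The exponents in (\ref{detineq}) range over a finite set which depends only on $n$ and the $c_j$. We fix $a_0\in(0,1]$ such that those which are positive are at least $a_0$.

\section{Convex potentials}

The Monge-Amp\`ere measure of a convex function $\psi$ on $\R^n$ is $\M\psi(A)=|\partial\psi(A)|$. We use the following standard facts \cite{F,M2}.
\begin{itemize}
\item It is weakly continuous under locally uniform convergence.
\item It increases when a convex function is added to $\psi$.
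\item The density of its absolutely continuous part is the determinant of the density of the absolutely continuous part of the matrix measure $D^2\psi$.
\end{itemize}
We also recall the theorem of Brenier \cite{Br,M1}.

\begin{theo}\label{brenier}
Let $\mathbf B$ be a ball and let $\mu$ be a compactly supported measure of mass $|\mathbf B|$. There is a convex function $u$ on $\mathbf B$ such that $\nabla u$ maps Lebesgue measure on $\mathbf B$ onto $\mu$. This coupling maximizes the integral of $\langle p,x\rangle$ among all couplings of the two measures.
\end{theo}

Fix $0<\eps<1$. For a cube $Q$ of large side $s$, let $\lambda Q$ be its concentric dilate. Choose a smooth function $\chi_Q:\R^n\to[0,1]$, supported in the interior of $Q$ and equal to $1$ at the points of $Q$ whose distance to $\partial Q$ is at least $s^{1-\eps}/2$. We may require $|D^i\chi_Q|\lesssim s^{i(\eps-1)}$ for $i=1,2$. For an affine plane $L$ we set
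$$G_Q(\psi,L)=\int_L\chi_Q\,d\M(\psi|_L),\qquad\eta_Q(\psi)=\mathrm{diam}\,\partial\psi(2Q).$$
These quantities do not change when an affine function is added to $\psi$. If $\dim L=k$, then $G_Q(\psi,L)\lesssim\eta_Q(\psi)^k$.

\begin{lem}\label{cont}
Let $\psi,\psi'$ be convex and $\eta$-Lipschitz on $2Q$. Let $L,L'$ be parallel $k$-planes at distance at most $s/4$. Then
$$|G_Q(\psi,L)-G_Q(\psi',L')|\lesssim s^{2\eps-1}\eta^{k-1}\Big(\sup_Q|\psi-\psi'|+\eta\,\dist(L,L')\Big).$$
\end{lem}
{\bf Proof:} Assume first that $L=L'$. By approximation, the functions may be taken smooth. Put $\psi_t=(1-t)\psi+t\psi'$. With all derivatives taken along $L$, the cofactor matrix of a Hessian is divergence-free, so
$$\frac d{dt}G_Q(\psi_t,L)=\int_L(\psi'-\psi)\,\tr\big(\cof(D^2\psi_t)\,D^2\chi_Q\big).$$
For $A\ge0$ we have $\det(A+\lambda I)\ge\lambda\,\tr\cof A$. With $\lambda=\eta/s$, the integral of $\det(D^2\psi_t+\lambda I)$ on $L\cap Q$ is the volume of a set of diameter $O(\eta)$. Hence $\int_{L\cap Q}\tr\cof(D^2\psi_t)\lesssim s\eta^{k-1}$, and the estimate follows.

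Now let $L'=L+h$ with $|h|=\dist(L,L')$. Then $G_Q(\psi',L')$ is the integral on $L$ of $\chi_Q(\cdot+h)$ against the measure of $\psi'(\cdot+h)|_L$. Replacing $\chi_Q(\cdot+h)$ by $\chi_Q$ costs $O(s^{\eps-1}|h|\eta^k)$. It remains to apply the first case to $\psi$ and $\psi'(\cdot+h)$. \qed

The next lemma says that the mass can be rearranged inside small cubes without much effect on the potential. Its central step is Ambrosio's stability argument for Brenier maps, reported in \cite{Gi}. We put $\kappa=1/(2n+4)$.

\begin{lem}\label{refine}
Let $Q$ be a dyadic cube of side $s$, let $\delta\le s/4$ be a power of $2$, and let $\psi$ be convex, with $\eta=\eta_Q(\psi)$. Let $\nu$ be a measure on $Q$ such that $\nu(q)\le\M\psi(q)$ for every dyadic cube $q\subset Q$ of side $\delta$. Then there is a convex function $\psi'$ on $\R^n$ such that $\M\psi'\ge\nu$, the function $\psi'-\psi$ is $O(\eta)$-Lipschitz on $2Q$, $\eta_Q(\psi')\lesssim\eta$, and
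$$\sup_{2Q}|\psi'-\psi|\lesssim s\eta\,(\delta/s)^\kappa.$$
\end{lem}
{\bf Proof:} The case $\eta=0$ is trivial. Let $U$ be the closure of $2Q$. After a translation, a scaling and the subtraction of a linear function, $Q$ is a unit cube centred at $0$ and the subgradients of $\psi$ on $U$ have norm at most $1$.

Let $\phi=\psi+\sqrt\delta\,|x|^2/2$ on $U$, and $\phi=+\infty$ elsewhere. Let $\mathbf B$ be a ball of radius $O(1)$ containing $\partial\psi(x)+\sqrt\delta\,x$ for all $x\in U$. The Legendre transform $\phi^*$ is differentiable. Its gradient $T$ maps Lebesgue measure on $\mathbf B$ onto a measure $\mu$ on $U$, and $\mu\ge\M\psi$ on $Q$.

In each $q$ with $\mu(q)>0$, replace the part $\frac{\nu(q)}{\mu(q)}\mu|_q$ of $\mu$ by $\nu|_q$. We obtain a measure $\mu'\ge\nu$, which is coupled with $\mu$ by displacements of length at most $\sqrt n\,\delta$. Let $T'=\nabla u$ be given by Theorem \ref{brenier} for $\mu'$. By optimality,
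$$\int_{\mathbf B}\langle p,T'(p)\rangle\,dp\ge\int_{\mathbf B}\langle p,T(p)\rangle\,dp-C\delta.$$
Using the strong convexity of $\phi$ and the identity $\phi^*(p)=\langle p,T(p)\rangle-\phi(T(p))$, we get
\begin{align*}
\frac{\sqrt\delta}2\int_{\mathbf B}|T'-T|^2&\le\int_{\mathbf B}\big(\phi(T')+\phi^*(p)-\langle p,T'\rangle\big)\,dp\\
&=\int\phi\,d(\mu'-\mu)+\int_{\mathbf B}\langle p,T-T'\rangle\,dp\;\lesssim\;\delta.
\end{align*}
Normalize $u$ so that $u-\phi^*$ has mean zero on $\mathbf B$. By Poincar\'e's inequality, $\int_{\mathbf B}|u-\phi^*|^2\lesssim\delta^{1/2}$. As $u-\phi^*$ is $O(1)$-Lipschitz, $\sup_{\mathbf B}|u-\phi^*|\lesssim\delta^\kappa$.

Set $\psi'(x)=\sup_{p\in\mathbf B}(\langle p,x\rangle-u(p))$. This function is $O(1)$-Lipschitz and $\M\psi'=\mu'$. On $U$, the function $\phi$ is given by the same formula with $\phi^*$ in place of $u$. So $|\psi'-\psi|\lesssim\delta^\kappa$ on $U$. \qed

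At the price of a constant factor, a potential can be exchanged for one quadratic form in each small cube.

\begin{lem}\label{quad}
Let $Q$, $\psi$, $\eta$ be as in Lemma \ref{refine}, and let $\delta\le s^{1-\eps}/(40\sqrt n)$ be a power of $2$. Consider a family of dyadic cubes $q\subset Q$ of side $\delta$, each containing a point at distance at least $s^{1-\eps}$ from $\partial Q$. Let $0<m_q\le\M\psi(q)$. Then there are positive definite matrices $B_q$ with
$$\det B_q\ge m_q,\qquad\eta_q(\psi)\lesssim\tr B_q,$$
and such that, for every $k$-plane $L$ with direction $H$,
$$\sum_{q:\ \dist(q,L)\le\delta}\det(B_q|_H)\lesssim G_Q(\psi,L)+s^{2\eps}(\delta/s)^\kappa\eta^k.$$
\end{lem}
{\bf Proof:} Subtracting a linear function, we assume that $\psi$ is $\eta$-Lipschitz on $2Q$. Apply Lemma \ref{refine} to the measure $\nu$ with density $m_q\delta^{-n}$ on each $q$. Put $\Psi=(\psi+\psi')/2$ and
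$$B_q=2\delta^{1-n}\,D^2\Psi(4q).$$
The absolutely continuous part of $D^2\psi'$ has determinant at least $m_q\delta^{-n}$ almost everywhere on $q$. Since $\det^{1/n}$ is concave and increasing, $\det B_q\ge m_q$.

Next, normalize $\delta=1$. Two applications of Poincar\'e's inequality bound the $L^1(4q)$ distance from $\psi$ to the affine functions by $C\Delta\psi(4q)$. The Lipschitz constant of a convex function on $3q$ is controlled by its norm in $L^1(4q)$ \cite[section 6.3]{EG}. Scaling back, $\eta_q(\psi)\lesssim\delta^{1-n}\Delta\psi(4q)\le\tr B_q$.

Let $\Psi_\delta$ be the convolution of $\Psi$ with a smooth probability density, supported in the ball of radius $9\sqrt n\,\delta$ and of size $\gtrsim\delta^{-n}$ on the ball of radius $8\sqrt n\,\delta$. On the $2\delta$-neighbourhood of $q$ we have $\chi_Q=1$ and $D^2\Psi_\delta\gtrsim\delta^{-1}B_q$. These neighbourhoods have bounded overlap. If $\dist(q,L)\le\delta$, the neighbourhood of $q$ contains a $k$-ball of $L$ of radius $\delta$. So the sum to be estimated is $\lesssim G_Q(\Psi_\delta,L)$.

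Finally, $\Psi_\delta$ is $O(\eta)$-Lipschitz on $Q$ and $\sup_Q|\Psi_\delta-\psi|\lesssim s\eta(\delta/s)^\kappa$. We conclude by the case $L=L'$ of Lemma \ref{cont}, whose proof only uses the Lipschitz bound on $Q$. \qed

\section{Proof of the factorization theorem}

We argue by induction on $n$. Throughout this section, Theorem \ref{fact} is assumed in all smaller dimensions, for all exponents and all $\alpha$. For $n=1$ nothing is assumed, and the flat cubes defined below do not occur.

\subsection{Splitting along a critical subspace}

Let $\rho_0,\rho_1,\rho_2$ be pseudo-ultrametrics on a finite set $E$. We say that a subset is of
\begin{itemize}
\item type 0 if $\max(\rho_1,\rho_2)>\rho_0$ on all its pairs of distinct elements,
\item type 1 if $\rho_1>\max(\rho_0,\rho_2)$ on these pairs,
\item type 2 if $\rho_2>\max(\rho_0,\rho_1)$ on these pairs.
\end{itemize}

\begin{lem}\label{mixed}
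Suppose that $g\ge0$ has sum at most $A_1A_2$ on all sets of type 0. Then $g\le g_1g_2$, where $g_i\ge0$ has sum at most $A_i$ on all sets of type $i$.
\end{lem}
{\bf Proof:} We use induction on $\#E$, and we may assume $A_1A_2>0$. Let $D$ be the largest of the three diameters of $E$. If $D=0$, non-empty sets of any type are singletons and we take $g_i=A_i$.

Otherwise choose $i$ such that the $\rho_i$-diameter is $D$, with $i=0$ if possible. The relation $\rho_i<D$ splits $E$ into at least two classes. If $i=0$, a set of type 1 or 2 lies in a single class, and we treat the classes separately with the same $A_1,A_2$.

Suppose $i=1$; the case $i=2$ is symmetric. Let $N_a$ be the largest sum of $g$ on a set of type 0 in the class $a$. A union of such sets, one in each class, is of type 0. Hence $\sum_aN_a\le A_1A_2$. We apply the induction hypothesis in the class $a$ with the constants $N_a/A_2$ and $A_2$. Since a set of type 2 lies in a single class, the result follows. \qed

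\begin{prop}\label{split}
Let $\K'$ be a compact set of unmixed data and $0<\alpha<1$. The conclusion of Theorem \ref{fact} holds, with a uniform constant, for all the products $\V_1\times\dots\times\V_m\subset\K'$ with the following property. There are a subspace $W\ne\{0\},\R^n$ and a set $J$ of indices such that $\sum_{j\in J}c_jk_j=\dim W$, and $H\subset W$ for all $j\in J$ and $H\in\V_j$.
\end{prop}
{\bf Proof:} For $j\notin J$, condition (\ref{feas}) gives $H_j\cap W=\{0\}$. For each $J$, the pairs formed by a datum of $\K'$ and such a subspace $W$ make up a compact set. So the angle between $H_j$ and $W$ is bounded below.

The data $(H_j)_{j\in J}$ in $W$ and $(P_{W^\perp}H_j)_{j\notin J}$ in $W^\perp$ are unmixed. For the first one, this is because its critical subspaces are critical for $(H_j)$. For the second one, use the identity
$$\dim(P_{W^\perp}H_j\cap V)=\dim(H_j\cap(W+V)),\qquad V\subset W^\perp.$$
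Up to isometries these data lie in fixed compact sets, so the induction hypothesis applies to them with uniform constants.

Write $x=(y,z)\in W\oplus W^\perp$, and use coordinates adapted to this sum. Put $a=\alpha/8$ and $\eps=a/2$. By Lemma \ref{good} we assume that all points are good, with $R_0$ large. Let $\rho_Y(e,e')$ be $0$ if $y,y'$ lie in the same dyadic cube of side $R_0$. Otherwise let it be the side of the smallest dyadic cube of $W$ containing both. Then $\rho_Y$ is a pseudo-ultrametric, and
$$\rho_Y\le2|y-y'|^{1/(1-\eps)},\qquad\rho_Y\ge|y-y'|/\sqrt n\ \text{ if }\ |y-y'|>\sqrt nR_0.$$
Define $\rho_Z$ in the same way, and set
$$\rho_0=d^{1/(1+4a)},\qquad\rho_1=\rho_Y^{1/(1+2a)},\qquad\rho_2=\rho_Z.$$
Distinct elements of a set of type 0 satisfy $r\ge R_0^{1-\eps}$ and
$$d\le(2r^{1/(1-\eps)})^{1+4a}\le r^{1+\alpha}.$$
So these sets are sheets, and Lemma \ref{mixed} gives $g\le g_1g_2$ with $A_1=A_2=1$.

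Consider the two layered sets
$$E_1=\big(E,\;y,\;\max(\rho_0,\rho_2)^{1+3a}\big),\qquad E_2=\big(E,\;z,\;\max(\rho_0,\rho_1)^{1+a}\big),$$
with sheets and chains defined by the exponent $a/2$ instead of $\alpha$. We have $(1+a/2)(1+2a)<1+3a$ and $1+a/2<1+a$. Hence a sufficiently separated sheet of $E_i$ is of type $i$. It follows that $g_i$ has bounded sums on all the sheets of $E_i$.

Now let $\Gamma$ be a sufficiently separated chain of $E$, with direction $H\in\V_j$.

If $j\in J$, its pairs satisfy $|y-y'|\ge r/2$, $|z-z'|\le r^{1-\alpha}$ and $d\le r$. Since $(1-\alpha)(1+3a)<1-\eps$ and $1+3a<1+4a$, the set $\Gamma$ is a chain of $E_1$ with direction $H$.

If $j\notin J$, its pairs satisfy $|z-z'|\gtrsim r$, $|y-y'|\le r$ and $d\le r$. Since $1+a<(1+2a)(1-\eps)$, the set $\Gamma$ is a chain of $E_2$ with direction $P_{W^\perp}H$.

We conclude by applying the induction hypothesis to $g_1$ on $E_1$ with the indices in $J$, and to $g_2$ on $E_2$ with the other indices. \qed

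\subsection{The induction on scales}

Fix $\K$, $\alpha$ and an integer $M$. Let $K$ be the best constant in Theorem \ref{fact} for layered sets with at most $M$ elements. The choice $w_j=1$ shows that $K\le M$. We have to bound $K$ independently of $M$. Put
$$\gamma=\frac\alpha4,\qquad\sigma=\frac{\kappa\gamma}{4n},\qquad\eps=\frac{\kappa\sigma}{10}.$$
Choose powers of two $s_0<s_1<\cdots$ with $s_i^{1+\sigma}\le s_{i+1}\le2s_i^{1+\sigma}$. Let $\delta_i$ be the largest power of two not exceeding $s_i^{1-\gamma}$. The number $s_0$ is large and will be fixed at the end. {\it The implied constants below depend neither on $s_0$ nor on $M$.}

Let $E$, $g$ and the $\V_j$ be given, with $\#E\le M$. We may assume that $g>0$ and that all points are good, with $R_0\le\delta_0$ and with $R_1$ equal to one of the $s_i$. For $F\subset E$, let $N(F)$ be the largest sum of $g$ on a sheet contained in $F$. We write $F\cap q$ for the set of $e\in F$ with $x(e)\in q$.

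A {\it cluster} of level $i$ is a non-empty set $F$ which lies over a dyadic cube $Q$ of side $s_i$ and has $d$-diameter at most $\sqrt n\,s_i$. Since $(1-\gamma)(1-\eps)(1+\alpha)>1$, two elements of $F$ lying over different cubes of side $\delta_i$ satisfy $r\ge1$ and $d\le r^{1+\alpha}$. Therefore
\begin{equation}\label{add}
N(F\cap q)=\sum_{q'\subset q}N(F\cap q')
\end{equation}
for each dyadic cube $q$ of side at least $\delta_i$, the sum being over its subcubes of side $\delta_i$.

\begin{prop}\label{fond}
There are $\zeta>0$, independent of $s_0$ and $M$, and constants $C_i\lesssim s_0^{n+1}+s_0^{-\zeta}K$ with the following property. Let $F$ be a cluster of level $i$ over $Q$. Let $\psi$ be a convex function such that
$$\M\psi(q)\ge N(F\cap q)$$
for all dyadic cubes $q\subset Q$ of side $\delta_i$. Then there are weights $w_j$ on $F$ with $g\le\prod_jw_j^{c_j}$ and
$$w_j(\Gamma)\le C_i\Big(G_Q(\psi,L)+s_i^{-\eps}\eta_Q(\psi)^{k_j}\Big)$$
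whenever $\Gamma\subset F$ is a chain of direction $H\in\V_j$ and $L=x(e)+H$ for some $e\in\Gamma$.
\end{prop}
{\bf Proof:} Write $\eta=\eta_Q(\psi)$. If $i=0$, then $g\le\M\psi(Q)\lesssim\eta^n$ on $F$, and a chain in $F$ has $O(s_0^n)$ elements. The weights $w_j=C\eta^{k_j}$ give $C_0\lesssim s_0^{n+1}$.

Let $i\ge1$, and put $s=s_i$, $t=s_{i-1}$, $\delta=\delta_i$. Note that $\delta/t\lesssim t^{-\gamma/2}$. Let $\Gamma$, $H$, $L$ be as in the statement, and let $k=k_j$. The weights constructed below will not depend on them. All the points of $\Gamma$ are within $(\sqrt n\,s)^{1-\alpha}\le\delta$ of $L$.

Call {\it children} the dyadic cubes $Q'\subset Q$ of side $t$ over which $F$ has an element. They are contained in $\{\chi_Q=1\}$, so
\begin{equation}\label{sum1}
\sum_{Q'}G_{Q'}(\psi,L)\le G_Q(\psi,L).
\end{equation}
We set
$$X=G_Q(\psi,L)+s^{-\eps}\eta^k,\qquad\theta=t^{2\eps}(\delta/t)^\kappa\eta^k.$$
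The number $\theta$ will bound the error made in one child. There are $O(t^{n\sigma})$ children, and $n\sigma+5\eps\le\kappa\gamma/2$. Hence
\begin{equation}\label{sum2}
\sum_{Q'}\theta\lesssim t^{-\eps}X.
\end{equation}

Since $N$ is subadditive, $N(F\cap Q')\le\M\psi(Q')$. We apply Lemma \ref{quad} to the children. As $s^{2\eps}(t/s)^\kappa\lesssim s^{-\eps}$, it provides matrices $B_{Q'}$ with $\det B_{Q'}\ge N(F\cap Q')$, $\eta_{Q'}(\psi)\lesssim\tr B_{Q'}$, and
\begin{equation}\label{sum3}
\sum_{Q':\ \Gamma\cap Q'\ne\emptyset}\det(B_{Q'}|_H)\lesssim X.
\end{equation}

The relation $d\le\sqrt n\,t$ splits $F\cap Q'$ into clusters of level $i-1$, and $\Gamma'=\Gamma\cap Q'$ lies in only one of them. We define the weights separately on each such cluster $F'$. Write $B=B_{Q'}$, with eigenvalues $\lambda_1\le\dots\le\lambda_n$. We say that $Q'$ is {\it round} if $\lambda_n\le t^{\eps/(2n)}\lambda_1$, and {\it flat} otherwise.

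\medskip
\noindent{\it Round children.} Let $\nu$ give the mass $N(F'\cap q')$ to each cube $q'\subset Q'$ of side $\delta_{i-1}$. By (\ref{add}), every cube $q\subset Q'$ of side $\delta$ satisfies
$$\nu(q)=N(F'\cap q)\le\M\psi(q).$$
Lemma \ref{refine}, applied in $Q'$, gives a potential $\psi'$ to which the proposition applies at level $i-1$. We take the resulting weights.

Let $L'$ be parallel to $L$ and pass through a point of $\Gamma'$. Then $\dist(L,L')\le\delta$, and Lemma \ref{cont} gives $G_{Q'}(\psi',L')\le G_{Q'}(\psi,L)+C\theta$. By roundness,
$$t^{-\eps}\eta_{Q'}(\psi')^k\lesssim t^{-\eps}(\tr B)^k\lesssim t^{-\eps/2}\det(B|_H).$$
Thus
\begin{equation}\label{round}
w_j(\Gamma')\le C_{i-1}\Big(G_{Q'}(\psi,L)+C\theta+Ct^{-\eps/2}\det(B|_H)\Big).
\end{equation}

\medskip
\noindent{\it Flat children.} Here the induction on scales stops. We claim that there are weights on $F'$, with $g\le\prod_jw_j^{c_j}$, such that for some fixed $\zeta\in(0,\eps/2]$,
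\begin{equation}\label{flat}
w_j(\Gamma')\lesssim G_{Q'}(\psi,L)+\theta+Kt^{-\zeta}\det(B|_H).
\end{equation}

Choose $l$ with $\lambda_{l+1}/\lambda_l\ge t^{\eps/(2n^2)}$, and put
$$\mu=\frac{a_0\eps}{2n^2},\qquad\varphi=t^{-\mu/(4n)},\qquad\Lambda=t^{\mu/(4\bar c)}.$$
Let $b_j$ be the minimum of $\det(B|_{H'})$ over $H'\in\V_j$, and let
$$\V_j'=\{H'\in\V_j:\ \det(B|_{H'})\le\Lambda b_j\}.$$
We apply Lemma \ref{det} with this $\varphi$ and distinguish two cases.

\medskip
Suppose first that some $(H_j)\in\prod_j\V_j'$ has $\sum_jc_j\dim H_j^{(l)}<l$. Then (\ref{detineq}) gives
$$\prod_j(\Lambda b_j)^{c_j}\ge t^{\mu/2}\det B=\Lambda^{2\bar c}\det B.$$
So $N(F')\le\prod_j(b_j/\Lambda)^{c_j}$. By the definition of $K$, there are weights with $w_j(\Gamma')\le Kb_j/\Lambda$. This implies (\ref{flat}).

\medskip
Suppose now that $\sum_jc_j\dim H_j^{(l)}=l$ for all $(H_j)\in\prod_j\V_j'$. Varying one subspace at a time, we see that $\dim H_j^{(l)}$ is constant on $\V'_j$. By Lemma \ref{comp} it equals $0$ or $k_j$. Let $J$ be the set of indices for which it equals $k_j$, and let $W=W_l$. Then $\sum_{j\in J}c_jk_j=\dim W$.

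For $j\in J$, every $H'\in\V_j'$ is within $O(\varphi)$ of $P_WH'$. Replace these subspaces by their projections. For $s_0$ large the new data lie in the neighbourhood $\K'$ of Lemma \ref{comp}, so Proposition \ref{split} applies to them.

Let $\alpha_1=\min(\alpha,\mu/(4n))$. The pairs of a chain of direction $H'$ lying over $Q'$ have $r\le\sqrt n\,t$, so they satisfy
$$\dist(x(e)-x(e'),P_WH')\le r^{1-\alpha}+C\varphi r\lesssim r^{1-\alpha_1}.$$
Such a chain is therefore a union of $O(1)$ chains of direction $P_WH'$ for the exponent $\alpha_1/2$. The chains with $j\notin J$ remain chains for this exponent, and the sheets for $\alpha_1/2$ are sheets for $\alpha$. Consequently, the conclusion of Theorem \ref{fact} holds on the subsets of $F'$, for the families $\V_j'$, with a constant $O(1)$.

Apply Lemma \ref{quad} in $Q'$ to the cubes $q$ of side $\delta$ with $m_q=N(F'\cap q)>0$. By (\ref{BL}),
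$$N(F'\cap q)\le\det B_q\lesssim\prod_j\Big(\min_{H'\in\V_j'}\det(B_q|_{H'})\Big)^{c_j}.$$
So we can factorize $g$ on each $F'\cap q$. We obtain weights $v_j$ on $F'$ with $g\le\prod_jv_j^{c_j}$, and with $v_j(\Gamma'\cap q)\lesssim\det(B_q|_H)$ if $H\in\V'_j$. Summing over $q$ by Lemma \ref{quad},
$$v_j(\Gamma')\lesssim G_{Q'}(\psi,L)+\theta\qquad\text{if }H\in\V_j'.$$

It remains to deal with the other directions. By (\ref{BL}) we have $N(F')\lesssim\prod_jb_j^{c_j}$. So the definition of $K$ gives weights $u_j$ on $F'$ with $g\le\prod_ju_j^{c_j}$ and $u_j(\Gamma')\lesssim Kb_j$ for all $H\in\V_j$. Put $\omega=\min_jc_j/(2\bar c)$ and
$$w_j=\min\big(v_j+\Lambda^{-\omega}u_j,\ \Lambda^{1/2}u_j\big).$$
At a point where the first term is the minimum for all $j$, we have $\prod_jw_j^{c_j}\ge\prod_jv_j^{c_j}\ge g$. At any other point, $w_{j_0}=\Lambda^{1/2}u_{j_0}$ for some $j_0$, and $w_j\ge\Lambda^{-\omega}u_j$ for all $j$. Then
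$$\prod_jw_j^{c_j}\ge\Lambda^{c_{j_0}/2-\omega\bar c}\prod_ju_j^{c_j}\ge g.$$
If $H\in\V_j'$, the first term of the minimum gives (\ref{flat}). If $H\notin\V'_j$, the second one gives
$$w_j(\Gamma')\lesssim K\Lambda^{1/2}b_j\le K\Lambda^{-1/2}\det(B|_H).$$
This proves the claim, with $\zeta=\min(\eps/2,\ \omega\mu/(4\bar c))$.

\medskip
We now add (\ref{round}) and (\ref{flat}) over the children met by $\Gamma$, using (\ref{sum1}), (\ref{sum2}) and (\ref{sum3}). Each child is either round or flat, so its term $G_{Q'}(\psi,L)$ is used only once. We find that one can take
$$C_i=(1+Cs_{i-1}^{-\zeta})\max(C_{i-1},C)+CKs_{i-1}^{-\zeta}.$$
For $s_0$ large, $\sum_is_i^{-\zeta}\le2s_0^{-\zeta}$ and $\prod_i(1+Cs_i^{-\zeta})\le2$. The bound on $C_i$ follows. \qed

\noindent{\bf Proof of Theorem \ref{fact}:} Take $R_1=s_i$ with $i$ so large that the good points form a cluster of level $i$ and lie over a single cube of side $\delta_i$. Let $x_0$ be one of them. Let $\psi$ be the multiple of $|x-x_0|$ such that $\M\psi$ is the unit mass at $x_0$. Then $\eta_Q(\psi)\lesssim1$ and $G_Q(\psi,L)\lesssim1$. Proposition \ref{fond} and Lemma \ref{good} give
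$$K\le Cs_0^{n+1}+Cs_0^{-\zeta}K.$$
We fix $s_0$ such that $Cs_0^{-\zeta}\le1/2$. Since $K$ is finite, it is bounded independently of $M$. \qed

\noindent{\bf Remark:} For a compact set of simple data, the second case for flat children cannot occur when $s_0$ is large. Proposition \ref{split} and the function $d$ are then unnecessary.

\section{Link with Fourier extension}

We prove Theorem \ref{wave}. Let $k$ be the codimension and write $x=(y,t)\in\R^{n-k}\times\R^k$. After cutting $S$ into finitely many pieces and permuting the coordinates, we have to consider
$$u_f(y,t)=\int_De^{i(\langle y,\xi\rangle+\langle t,h(\xi)\rangle)}f(\xi)\,d\xi.$$
Here $D$ is compact, and $h:\R^{n-k}\to\R^k$ has a bounded, $\beta$-H\"older differential. The normal space at $\xi$ is the graph $\{(V(\xi)t,t):t\in\R^k\}$, where $V(\xi)=-dh(\xi)^*$.

It is enough to show that
\begin{equation}\label{goal}
\sum_{t\in\Z^k}\int w(\lfloor y\rfloor,t)\,|u_f(y,t)|^2\,dy\lesssim\|f\|_2^2.
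\end{equation}
Indeed, translates and derivatives of $u_f$ are of the form $u_{f'}$ with $|f'|\lesssim|f|$. We may thus integrate (\ref{goal}) over the translations in $t$ by $[0,1)^k$, and then use Sobolev's inequality on unit cubes.

Choose $1/(1+\beta)<\mu<\mu'<1$, and put
$$\rho_i=2^{-\mu i},\qquad\ell_i=2^{\mu'i},\qquad a=\min(1-\mu',\mu\beta),\qquad\alpha=a/4.$$
We use Lemma \ref{good} in $\R^k$ with $\eps=a/2$. The weight $w$ is at most twice the average, over the grids, of its restrictions to good values of $t$. So we may assume that $w$ is supported on good values of $t$, all of which lie in one cube $I_*$ of side $2^{i_*}$. A dyadic cube $I\subset I_*$ of side $2^i$ is said to be of level $i$, and $t_I\in\Z^k$ denotes its lowest corner.

For $I$ of level $0$, let $w_I(y,\xi)=w(\lfloor y\rfloor,t_I)$. For $J$ of level $i+1$, define
\begin{align*}
\tilde w_J(y,\xi)&=\sum_{I\subset J\text{ of level }i}w_I\big(y+V(\xi)(t_I-t_J),\,\xi\big),\\
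w_J(y,\xi)&=\sup\big\{\tilde w_J(y',\xi'):\ |y'-y|<\ell_{i+1},\ |\xi'-\xi|<3\rho_i\big\}.
\end{align*}
The function $w_J$ is bounded and lower semicontinuous. Let $A_i$ be the best constant in
$$\sum_{I\text{ of level }i}\int w_I(y,\xi)\,|u_f(y,t_I)|^2\,dy\le A_i\|f\|_2^2,$$
for all $\xi$ and all $f$ supported in $D\cap B(\xi,\rho_i)$. Since $D$ is covered by finitely many unit balls, (\ref{goal}) follows from $A_0\lesssim1$. This is the content of the next two lemmas.

\begin{lem}
There is $\zeta>0$ such that $A_i\le(1+C2^{-\zeta i})A_{i+1}$ for $0\le i<i_*$.
\end{lem}
{\bf Proof:} Let $f$ be supported in $D\cap B(\xi,\rho_i)$. We first separate the frequencies. Take a smooth function $\phi\ge0$ supported in the unit ball, with $\|\phi\|_2=1$. Put $\rho=\rho_{i+1}$ and
$$f_{\xi'}=\rho^{-(n-k)/2}\,\phi\big((\cdot-\xi')/\rho\big)\,f.$$
This function vanishes unless $|\xi'-\xi|<3\rho_i$. We have $\int\|f_{\xi'}\|_2^2\,d\xi'=\|f\|_2^2$. By Plancherel's theorem in $\xi'$,
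$$\int|u_{f_{\xi'}}(\cdot,t)|^2\,d\xi'=|u_f(\cdot,t)|^2*\Phi.$$
Here $\Phi$ is the dilate by $1/\rho$ of a fixed Schwartz probability density which is positive at $0$. Its mass on $B(0,\ell_{i+1})$ is at least $(1+C2^{-(\mu'-\mu)i})^{-1}$. By the definition of $w_J$,
\begin{align}
\sum_J\int\tilde w_J(y,\xi)|u_f(y,t_J)|^2dy
&\le(1+C2^{-(\mu'-\mu)i})\int\sum_J\int w_J(y,\xi')|u_{f_{\xi'}}(y,t_J)|^2dy\,d\xi'\nonumber\\
&\le(1+C2^{-(\mu'-\mu)i})\,A_{i+1}\|f\|_2^2,\label{orth}
\end{align}
where $J$ runs over the cubes of level $i+1$.

Next we move along the normal space. The differences $\tau=t_I-t_J$ take $2^k$ values, all of size $O(2^i)$. Let
$$\Omega(\xi')=h(\xi')-h(\xi)-dh(\xi)(\xi'-\xi),\qquad f^\tau=(e^{i\langle\tau,\Omega\rangle}-1)f.$$
Then $\|f^\tau\|_2\lesssim\theta\|f\|_2$ with $\theta=2^i\rho_i^{1+\beta}$, and
$$|u_f(y+V(\xi)\tau,t_J+\tau)|^2=|u_f+u_{f^\tau}|^2(y,t_J)\le\Big((1+\theta)|u_f|^2+(1+\theta^{-1})|u_{f^\tau}|^2\Big)(y,t_J).$$
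After the change of variable $y\mapsto y+V(\xi)\tau$, the sum defining $A_i$ is thus at most
$$\sum_J\int\tilde w_J(y,\xi)\Big((1+\theta)|u_f|^2+(1+\theta^{-1})\sum_\tau|u_{f^\tau}|^2\Big)(y,t_J)\,dy.$$
We apply (\ref{orth}) to $f$ and to each $f^\tau$. Since $\theta=2^{-(\mu(1+\beta)-1)i}$, the lemma follows. \qed

\begin{lem}
One has $A_{i_*}\lesssim1$.
\end{lem}
{\bf Proof:} By Plancherel's theorem, it suffices to bound $w_{I_*}(y,\xi)$ when $\xi$ is within $\rho_{i_*}$ of a point $\xi_*\in D$. Unwinding the definition, $w_{I_*}(y,\xi)$ is a supremum of sums
$$\sum_{I\text{ of level }0}w(\lfloor y_I\rfloor,t_I).$$
In such a sum, each cube $I$ carries a pair $(y_I,\xi_I)$, and $\xi_{I_*}=\xi$. If $I$ has level $i$ and parent $J$, then
$$|\xi_I-\xi_J|\le3\rho_i,\qquad|y_I-y_J-V(\xi_I)(t_I-t_J)|\le\ell_{i+1}.$$
It follows that $|\xi_I-\xi_*|\lesssim\rho_i$. So the points $z_I=y_I-V(\xi_*)t_I$ satisfy
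$$|z_I-z_J|\lesssim\ell_i+2^i\rho_i^\beta\lesssim2^{(1-a)i}.$$

Let $I\ne I'$ be of level $0$, with $t_I$ and $t_{I'}$ good, and let $i$ be the level of the smallest cube containing both. Summing the previous estimate gives $|z_I-z_{I'}|\lesssim2^{(1-a)i}$. On the other hand, goodness gives $|t_I-t_{I'}|\gtrsim2^{(1-a/2)i}$. Hence the distinct lattice points $x_I=(\lfloor y_I\rfloor,t_I)$ satisfy
$$\dist(x_I-x_{I'},H)\lesssim|x_I-x_{I'}|^{1-a/2},$$
where $H$ is the normal space at $\xi_*$. They form a union of $O(1)$ chains of direction $H$ for the exponent $\alpha=a/4$. The sum is therefore $O(1)$. \qed

This completes the proof of Theorem \ref{wave}, and with it the proof of Theorem \ref{main}.

\begin{thebibliography}{99}
\bibitem{B} F. Barthe, On a reverse form of the Brascamp-Lieb inequality, {\it Invent. Math.} 134 (1998), 335--361.
\bibitem{BBBCF} J. Bennett, N. Bez, S. Buschenhenke, M. G. Cowling and T. C. Flock, On the nonlinear Brascamp-Lieb inequality, {\it Duke Math. J.} 169 (2020), 3291--3338.
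\bibitem{BBFL} J. Bennett, N. Bez, T. C. Flock and S. Lee, Stability of the Brascamp-Lieb constant and applications, {\it Amer. J. Math.} 140 (2018), 543--569.
\bibitem{BCCT} J. Bennett, A. Carbery, M. Christ and T. Tao, The Brascamp-Lieb inequalities: finiteness, structure and extremals, {\it Geom. Funct. Anal.} 17 (2008), 1343--1415.
\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, On the multilinear restriction and Kakeya conjectures, {\it Acta Math.} 196 (2006), 261--302.
\bibitem{Br} Y. Brenier, Polar factorization and monotone rearrangement of vector-valued functions, {\it Comm. Pure Appl. Math.} 44 (1991), 375--417.
\bibitem{Ca} H. Cairo, A counterexample to the Mizohata-Takeuchi conjecture, arXiv:2502.06137.
\bibitem{CHV} A. Carbery, T. S. H\"anninen and S. I. Valdimarsson, Multilinear duality and factorisation for Brascamp-Lieb-type inequalities, {\it J. Eur. Math. Soc.} 25 (2023).
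\bibitem{CV} A. Carbery and S. I. Valdimarsson, The endpoint multilinear Kakeya theorem via the Borsuk-Ulam theorem, {\it J. Funct. Anal.} 264 (2013).
\bibitem{Cur} {\it Endpoint curved Kakeya-Brascamp-Lieb inequalities and low regularity}, preprint, arXiv:2612.20799.
\bibitem{EG} L. C. Evans and R. F. Gariepy, {\it Measure theory and fine properties of functions}, CRC Press, 1992.
\bibitem{F} A. Figalli, {\it The Monge-Amp\`ere equation and its applications}, European Mathematical Society, 2017.
\bibitem{Gi} N. Gigli, On H\"older continuity-in-time of the optimal transport map towards measures along a curve, {\it Proc. Edinb. Math. Soc.} 54 (2011).
\bibitem{G1} L. Guth, The endpoint case of the Bennett-Carbery-Tao multilinear Kakeya conjecture, {\it Acta Math.} 205 (2010), 263--286.
\bibitem{G2} L. Guth, A short proof of the multilinear Kakeya inequality, arXiv:1409.4683.
\bibitem{M1} R. J. McCann, Existence and uniqueness of monotone measure-preserving maps, {\it Duke Math. J.} 80 (1995), 309--323.
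\bibitem{M2} R. J. McCann, A convexity principle for interacting gases, {\it Adv. Math.} 128 (1997), 153--179.
\bibitem{NTV} F. Nazarov, S. Treil and A. Volberg, The $Tb$-theorem on non-homogeneous spaces, {\it Acta Math.} 190 (2003), 151--239.
\bibitem{S} D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018).
\bibitem{T} T. Tao, Sharp bounds for multilinear curved Kakeya, restriction and oscillatory integral estimates away from the endpoint, arXiv:1907.11342.
\bibitem{Z} R. Zhang, The endpoint perturbed Brascamp-Lieb inequalities with examples, {\it Anal. PDE} 11 (2018), 555--581.
\bibitem{ZK} P. Zorin-Kranich, Kakeya-Brascamp-Lieb inequalities, {\it Collect. Math.} 71 (2020).
\end{thebibliography}

\end{document}
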